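\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\supp}{supp}

\title{Orbital stability of multi-Q-balls with charges of arbitrary signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that sums of Lorentz-boosted stable standing waves (Q-balls) of the complex nonlinear Klein--Gordon equation in three dimensions are orbitally stable in the energy space for all positive times. The number of Q-balls and the signs of their charges are arbitrary, and the cubic--quintic nonlinearity is included. We require that the Q-balls do not collide and that their relative Lorentz factors and frequencies satisfy $\gamma_{jk}>1+|\omega_j-\omega_k|$. This holds for all distinct velocities when the frequencies agree, and for all frequencies when $\gamma_{jk}\geq3$. Nothing is assumed about internal modes or threshold resonances. The proof combines a pseudodifferential Lyapunov functional, which treats particles and antiparticles separately, with a global Strichartz estimate away from the Q-balls.
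\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
In this article, we consider the complex nonlinear Klein--Gordon equation
\begin{equation}\label{KG}\tag{NLKG}
\partial_t^2u-\Delta u+u=f(u),\qquad f(u)=g(|u|^2)u,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
The model case is $f(u)=|u|^2u-\kappa|u|^4u$ with $\kappa>0$, which comes from the sextic potential commonly used in field theory. The standing waves $e^{-i\omega t}q_\omega(x)$ of \eqref{KG} are called Q-balls, after Coleman \cite{Col}. Their charge has the sign of $\omega$, and those with $\omega<0$ are also called anti-Q-balls. The orbital stability of one Q-ball is classical, see Shatah \cite{Sh}, Grillakis--Shatah--Strauss \cite{GSS} and Stuart \cite{St}. We ask whether a sum of stable Q-balls with different velocities remains close to such a sum for all $t\geq0$.

For other dispersive models this question has been studied extensively. Martel, Merle and Tsai proved the stability of sums of solitons in the energy space for subcritical gKdV equations \cite{MMT1}. In \cite{MMT2} they treated Schr\"odinger equations, assuming that the nonlinearity is flat at the origin and that the relative speeds are large enough. Perelman \cite{Pe} and Rodnianski--Schlag--Soffer \cite{RSS} obtained asymptotic stability for Schr\"odinger equations, for localized perturbations and under spectral hypotheses on the linearized operators.

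For Klein--Gordon equations, multi-solitons were constructed by C\^ote--Mu\~noz \cite{CMu} and C\^ote--Martel \cite{CMa} in the real case. For complex fields with a pure power nonlinearity, Bellazzini--Ghimenti--Le Coz \cite{BGL} constructed solutions converging to sums of stable boosted Q-balls. The stability results closest to ours concern real fields. Yuan \cite{Yu} proved conditional stability in dimension one, for nonlinearities which are defocusing at small amplitudes. Chen--Jendrej \cite{CJ} proved conditional asymptotic stability for the cubic equation in dimension three. In both works the solitons are unstable and carry no charge. The interaction of Q-balls and anti-Q-balls has been investigated numerically, see for example \cite{BS}. To our knowledge, no stability theorem valid for all times was available for a sum of two or more Q-balls of \eqref{KG}.

In this paper, we prove such a theorem for any number of Q-balls. More precisely, let their frequencies be $\omega_j$ and their velocities $v_j$. We assume that the Lorentz factor $\gamma_{jk}$ of each relative velocity exceeds $1+|\omega_j-\omega_k|$. Then a perturbation of size $\alpha$ of a non-colliding configuration with separations of order $L$ stays of size $O(\alpha+e^{-cL})$, up to translations and phases. See Theorem \ref{main} and Corollary \ref{sextic}.

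The charge is what prevents a direct transposition of \cite{MMT2,Yu}. The functionals used there are sums of conserved densities, with coefficients that change across walls placed between the solitons. The flux of momentum through a wall is quadratic in the velocity of a wave relative to the wall, and it has a sign. A change in the coefficient of the charge adds a flux which is linear in this velocity. For the Schr\"odinger equation, the linear term is removed by adjusting the speed of the wall. For \eqref{KG}, it has opposite signs for particles and antiparticles, so no single wall serves both. We therefore use a functional which is not the integral of a local density.

\subsection{Organization and notations}
\subsubsection{Organization}
The hypotheses and the main results are stated in \S\ref{sub:main}, and the proof is outlined in \S\ref{sub:sketch}. Section \ref{sec:one} contains the Cauchy theory, the linear estimates and the coercivity near one Q-ball. In Section \ref{sec:symbol}, we construct the symbol of the Lyapunov functional. The dispersive estimates away from the Q-balls are proved in Section \ref{sec:disp}, and the monotonicity of the functional in Section \ref{sec:mono}. Theorem \ref{main} is proved in Section \ref{sec:proof}. One linear decay estimate is left to Appendix \ref{app}.

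\subsubsection{Notations}
We write $\Box=\partial_t^2-\Delta$, $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, $\Lambda=(1-\Delta)^{1/2}$ and $v(\xi)=\xi/\langle\xi\rangle$. The energy space is $\HH=H^1\times L^2$, and $\vec u=(u,\partial_tu)$. All functions are complex valued, and we use the real inner product $\langle u,w\rangle=\Ree\int u\overline w\,dx$. We set
\[
\norm{u}_*=\norm{u}_{L^6}+\norm{u}_{L^{18}},\qquad \norm{u}_{Y(I)}=\Big(\int_I\norm{u(t)}_*^3\,dt\Big)^{1/3}.
\]
The letter $y$ stands for $x/t$. A function of $y$ is regarded as a function of $(t,x)$ through this substitution. The notation $X\lesssim X'$ means $X\leq CX'$, where $C$ depends only on $g$ and on the fixed parameters of the configuration.

\subsection{Main results}\label{sub:main}
\subsubsection{Assumptions}
Fix $m\geq1$, frequencies $\omega_1,\dots,\omega_m\in(-1,1)$ and velocities $v_1,\dots,v_m\in\R^3$ with $|v_j|<1$. Let
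\[
\gamma_j=(1-|v_j|^2)^{-1/2},\qquad \gamma_{jk}=\gamma_j\gamma_k(1-v_j\cdot v_k).
\]
We make the following hypotheses.
\begin{itemize}
\item[(H1)] $g\in C^1([0,\infty),\R)$ and $|g(s)|+s|g'(s)|\lesssim s+s^2$.
\item[(H2)] For each $j$ and for $\omega$ near $\omega_j$, the equation $-\Delta q+(1-\omega^2)q=f(q)$ has a positive radial solution $q_\omega$, and $\omega\mapsto q_\omega\in H^1$ is $C^1$. At $\omega=\omega_j$, the operator
\[
L_+=-\Delta+1-\omega^2-g(q_\omega^2)-2q_\omega^2g'(q_\omega^2)
\]
has exactly one negative eigenvalue, its kernel is spanned by $\partial_1q_\omega,\partial_2q_\omega,\partial_3q_\omega$, and $\frac{d}{d\omega}\big(\omega\norm{q_\omega}_{L^2}^2\big)<0$.
\item[(H3)] $\gamma_{jk}>1+|\omega_j-\omega_k|$ for all $j\neq k$.
\end{itemize}
Hypothesis (H2) is the usual criterion for the stability of a single Q-ball \cite{GSS}. We recall that $q_\omega$ is $C^2$ and decays exponentially together with its first two derivatives, see \cite{BL}.

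\subsubsection{Boosted Q-balls}
Let $\Gamma_j$ be the matrix which multiplies $v_j$ by $\gamma_j$ and fixes the vectors orthogonal to $v_j$. We set
\begin{equation}\label{Qj}
Q_j(x)=e^{i\omega_j\gamma_jv_j\cdot x}q_{\omega_j}(\Gamma_jx),\qquad \vec Q_j=\big(Q_j,\,-v_j\cdot\nabla Q_j-i\omega_j\gamma_j^{-1}Q_j\big).
\end{equation}
Then $e^{-i\omega_jt/\gamma_j}\vec Q_j(x-v_jt)$ solves \eqref{KG}. For $\mathbf x=(x_1,\dots,x_m)\in(\R^3)^m$ and $\vartheta\in\R^m$, we write
\[
\vec R[\mathbf x,\vartheta]=\sum_{j=1}^me^{i\vartheta_j}\vec Q_j(\cdot-x_j).
\]

\subsubsection{Orbital stability}
Our main result is the following.

\begin{theorem}[Orbital stability]\label{main}
Assume (H1), (H2) and (H3). Let $\mathbf X=(X_1,\dots,X_m)\in(\R^3)^m$ satisfy
\begin{equation}\label{nocoll}
X_j+sv_j\neq X_k+sv_k\qquad\text{for all $s\geq0$ and $j\neq k$.}
\end{equation}
There exist $A,c,\alpha_0,L_0>0$ with the following property. Let $L\geq L_0$, $0\leq\alpha\leq\alpha_0$, $\vartheta^0\in\R^m$, and suppose that
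\[
\norm{\vec u(0)-\vec R[L\mathbf X,\vartheta^0]}_\HH\leq\alpha .
\]
Then the solution of \eqref{KG} exists on $[0,\infty)$, and for every $t\geq0$ there are $\mathbf x(t)$ and $\vartheta(t)$ such that
\begin{equation}\label{concl}
\norm{\vec u(t)-\vec R[\mathbf x(t),\vartheta(t)]}_\HH\leq A(\alpha+e^{-cL}),\qquad |x_j(t)-LX_j-v_jt|\leq A(\alpha+e^{-cL})\,t .
\end{equation}
\end{theorem}

\begin{remark}
If all the frequencies are equal, (H3) only says that the velocities are distinct. Since $|\omega_j|<1$, it holds for all frequencies as soon as $\gamma_{jk}\geq3$. For a Q-ball and its anti-Q-ball it reads $\gamma_{12}>1+2|\omega|$. For small velocities we have $\gamma_{jk}-1\approx\frac12|v_j-v_k|^2$, and (H3) is of the same type as the condition on the relative speeds in \cite{MMT2}.
\end{remark}

\begin{remark}
We do not prove stability when (H3) fails, and we do not claim that (H3) is necessary. The mass-subcritical pure powers of \cite{BGL} do not satisfy (H1) and are not covered. Asymptotic stability is not addressed.
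\end{remark}

For the sextic potential, (H2) can be verified for all large Q-balls.

\begin{corollary}\label{sextic}
Let $f(u)=|u|^2u-\kappa|u|^4u$ with $\kappa>3/16$, and let $\omega_*=(1-\frac{3}{16\kappa})^{1/2}$. There is $\omega^*\in(\omega_*,1)$ such that the conclusion of Theorem \ref{main} holds whenever $\omega_*<|\omega_j|<\omega^*$ for all $j$, and (H3) and \eqref{nocoll} are satisfied.
\end{corollary}

\begin{proof}
Write $q_\omega(x)=\kappa^{-1/2}\phi_\mu(\kappa^{-1/2}x)$ with $\mu=\kappa(1-\omega^2)$, so that $-\Delta\phi_\mu+\mu\phi_\mu=\phi_\mu^3-\phi_\mu^5$. By \cite[Theorem 2]{LR}, for $0<\mu<3/16$ this equation has a unique positive radial solution, and the kernel of its linearization is spanned by the $\partial_i\phi_\mu$. The implicit function theorem gives the $C^1$ dependence on $\mu$.

By uniqueness, $\phi_\mu$ is a dilate of the constrained minimizer of \cite{BL}. Hence $L_+\geq0$ on a hyperplane, and $L_+$ has at most one negative eigenvalue. It has at least one, since $\partial_1q_\omega$ lies in its kernel and changes sign.

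Finally, let $M(\mu)=\norm{\phi_\mu}_{L^2}^2$. By \cite[Theorem 4]{LR}, $(\frac3{16}-\mu)M'(\mu)/M(\mu)\to3$ as $\mu\nearrow\frac3{16}$. Therefore
\[
\frac{d}{d\omega}\big(\omega\norm{q_\omega}_{L^2}^2\big)=\kappa^{1/2}\big(M(\mu)-2\kappa\omega^2M'(\mu)\big)<0
\]
when $|\omega|-\omega_*$ is positive and small.
\end{proof}

\subsection{Sketch of key ideas}\label{sub:sketch}
\subsubsection{A wave travelling between two Q-balls}
The perturbations of the $j$-th Q-ball are controlled by a combination $S_j$ of energy, momentum and charge. A free particle or antiparticle of momentum $\xi$ contributes $\gamma_j(\langle\xi\rangle-v_j\cdot\xi)\mp\omega_j$ to $S_j$. Suppose that it leaves the $j$-th Q-ball and catches up with the $k$-th one. Hypothesis (H3) says that it contributes less to $S_k$ than to $S_j$.

\subsubsection{The escape symbol}
We use this ordering to construct a positive symbol which decreases along free trajectories and agrees with the symbol of $S_j$ near the $j$-th Q-ball. There is one symbol for each sign of the charge. Observables of this kind are familiar from the propagation estimates of $N$-body scattering \cite{SiSo,Gr}. Quantizing the two symbols, and restoring the nonlinear energy near each Q-ball, we obtain the Lyapunov functional.

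\subsubsection{The nonlinear error}
A pseudodifferential functional is not compatible with the nonlinear term, and the resulting error carries no decaying weight in time. We must therefore show that $f(u)\in L^1_tL^2_x$ outside narrow cones around the Q-balls, without knowing the dynamics inside these cones. A Morawetz estimate shows that what leaks out of the cones is square summable over dyadic time intervals. Each leak is localized in space and disperses afterwards, and this gives a global Strichartz bound.

\subsubsection{The local charges}
The functional $S_j$ is coercive only when the charge is controlled. Since (H3) is an open condition, the monotonicity also holds with $\omega_j$ replaced by $\omega_j\pm\eta$. In the spirit of \cite{MMT2}, this bounds the variation of each local charge.

\section{Linear estimates and the theory for one Q-ball}\label{sec:one}

\subsection{Strichartz estimates and the Cauchy problem}
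We use the following estimates for the Klein--Gordon group in $\R^3$, see \cite{MNO}. If $\theta\in[0,1]$, $q>2$, $\frac2q=(2+\theta)(\frac12-\frac1r)$ and $2s=(4+\theta)(\frac12-\frac1r)$, then $\norm{e^{\pm it\Lambda}\phi}_{L^q_tB^{-s}_{r,2}}\lesssim\norm{\phi}_{L^2}$. Take $q=5/2$ and $\theta=0,1$, and use the embeddings $B^{1/5}_{10,2}\subset L^{30}$ and $B^{1/3}_{30/7,2}\subset L^6$. Note also that, by H\"older's inequality,
\begin{equation}\label{interp}
\norm{w}_{Y(I)}\lesssim\norm{w}_{L^{5/2}(I;L^6\cap L^{30})}^{5/6}\norm{w}_{L^\infty(I;L^6)}^{1/6}.
\end{equation}
It follows that a solution of $(\Box+1)w=h$ on an interval $I\ni t_0$ satisfies
\begin{equation}\label{Str}
\norm{\vec w}_{L^\infty(I;\HH)}+\norm{w}_{L^{5/2}(I;L^6\cap L^{30})}+\norm{w}_{Y(I)}\lesssim\norm{\vec w(t_0)}_\HH+\norm{h}_{L^1(I;L^2)} .
\end{equation}
Hypothesis (H1) gives $|f(u)|\lesssim|u|^3+|u|^5$ and $|f'(u)|\lesssim|u|^2+|u|^4$. These terms are estimated by
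\begin{equation}\label{Holder}
\norm{(|w|^2+|w|^4)z}_{L^2}\lesssim(1+\norm{w}_{L^6}^2)\norm{w}_*^2\norm{z}_* ,
\end{equation}
which is H\"older's inequality with $\frac12=\frac36=\frac26+\frac3{18}$.

By a solution of \eqref{KG} we mean one with $\vec u\in C(I;\HH)$ and $u\in Y(I')$ for every compact $I'\subset I$. The following facts are standard consequences of \eqref{Str} and \eqref{Holder}; see \cite{ShSt} for the method.
\begin{itemize}
\item[(F1)] Maximal solutions exist and are unique. Two solutions whose data agree in a ball agree in its domain of dependence. The local conservation laws of energy and momentum hold in the sense of distributions.
\item[(F2)] If $\norm{\vec u(t_0)}_\HH$ is small, then $u$ is global and $\norm{\vec u}_{L^\infty(\R;\HH)}+\norm{u}_{Y(\R)}\lesssim\norm{\vec u(t_0)}_\HH$.
\item[(F3)] Let $(\Box+1)w=f(w)+h$ on $I=[t_0,t_0+1]$, with $\norm{\vec w}_{L^\infty(I;\HH)}+\norm{w}_{Y(I)}\leq M$. If $\delta=\norm{\vec u(t_0)-\vec w(t_0)}_\HH+\norm{h}_{L^1(I;L^2)}$ is small in terms of $M$, then $u$ exists on $I$ and $\norm{\vec u-\vec w}_{L^\infty(I;\HH)}\leq C(M)\delta$.
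\end{itemize}

Sources which are localized in space obey a better estimate than \eqref{Str}.

\begin{lemma}\label{decay}
Let $s\geq1$ and $(\Box+1)w=0$. If $\vec w(s)$ is supported in $\{|x|\leq s\}$, then
\[
\norm{w(t)}_{L^6}\lesssim(s/t)^{2/3}\norm{\vec w(s)}_\HH\qquad\text{for all $t\geq s$.}
\]
\end{lemma}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

\begin{corollary}\label{cube}
Let $1\leq T\leq\tau$ and $I_n=[2^nT,2^{n+1}T]\cap[T,\tau]$ for $n\geq0$. If $(\Box+1)w=h$, $\vec w(T)=0$ and $h$ is supported in $\{|x|\leq t\}$, then
\[
\norm{w}_{Y([T,\tau])}\lesssim\Big(\sum_{n}\norm{h}_{L^1(I_n;L^2)}^3\Big)^{1/3}.
\]
\end{corollary}
\begin{proof}
By \eqref{interp}, \eqref{Str} and Lemma \ref{decay}, the free wave with data $(0,h(s))$ at time $s$ has $Y([t_1,\infty))$ norm at most $C(s/t_1)^{1/9}\norm{h(s)}_{L^2}$, for every $t_1\geq s$. Duhamel's formula and Minkowski's inequality give
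\[
\norm{w}_{Y(I_n)}\lesssim\sum_{k\leq n}2^{-(n-k)/9}\norm{h}_{L^1(I_k;L^2)}.
\]
We conclude by Young's inequality in $\ell^3$.
\end{proof}

\subsection{Conserved quantities}
Let $F(u)=\frac12\int_0^{|u|^2}g(s)\,ds$. The energy, momentum and charge of $\vec w=(w_0,w_1)\in\HH$ are
\[
E=\int\tfrac12\big(|w_1|^2+|\nabla w_0|^2+|w_0|^2\big)-F(w_0)\,dx,\qquad P=-\langle w_1,\nabla w_0\rangle,\qquad \Ch=\Imm\int w_0\overline{w_1}\,dx .
\]
For $\nu\in\R$ we set
\[
S_{j,\nu}=\gamma_j(E-v_j\cdot P)-\nu\,\Ch,\qquad S_j=S_{j,\omega_j},\qquad K_{j,\nu}=\gamma_j(\partial_t+v_j\cdot\nabla)+i\nu .
\]
We denote by $S^0_{j,\nu}$ the quadratic form obtained from $S_{j,\nu}$ by omitting $F$. For $h\in L^1_tL^2_x$, and $w$ in the solution class above, the usual computation gives
\begin{align}
\tfrac{d}{dt}S_{j,\nu}(\vec w)&=\langle h,K_{j,\nu}w\rangle&&\text{if }(\Box+1)w=f(w)+h,\label{dS}\\
\tfrac{d}{dt}S^0_{j,\nu}(\vec w)&=\langle h,K_{j,\nu}w\rangle&&\text{if }(\Box+1)w=h.\label{dS0}
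\end{align}

The quadratic forms are diagonal in the half-wave variables
\[
a_+[\vec w]=\tfrac12(\Lambda w_0+iw_1),\qquad a_-[\vec w]=\tfrac12(\Lambda\overline{w_0}+i\overline{w_1}).
\]
Indeed, $w_0=\Lambda^{-1}(a_++\overline{a_-})$ and $w_1=-i(a_+-\overline{a_-})$. Substituting, we find that the cross terms cancel, that $\sum_\pm\norm{a_\pm}_{L^2}^2=\frac12\norm{\vec w}_\HH^2$, and that
\begin{equation}\label{diag}
S^0_{j,\nu}(\vec w)=\sum_\pm\big\langle s_{j,\pm\nu}(D)a_\pm,a_\pm\big\rangle,\qquad s_{j,\nu}(\xi)=\gamma_j\big(1-v_j\cdot v(\xi)\big)-\frac{\nu}{\langle\xi\rangle},
\end{equation}
where $D=-i\nabla$. If $(\Box+1)w=h$, then
\begin{equation}\label{half}
\partial_ta_\pm=-i\Lambda a_\pm+\tfrac i2h^\pm,\qquad h^+=h,\quad h^-=\overline h .
\end{equation}

\subsection{Coercivity}
Let $d_j(\vec w)$ be the distance in $\HH$ from $\vec w$ to the orbit $\{e^{i\vartheta}\vec Q_j(\cdot-x)\}$. The next lemma is known, see \cite{GSS,St,BGL}. We include the argument in the form that we need.

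\begin{lemma}\label{coer}
There are $c,N>0$ such that, if $d_j(\vec w)$ is small enough, then
\[
|S_j(\vec w)-S_j(\vec Q_j)|\lesssim d_j(\vec w)^2,\qquad S_j(\vec w)-S_j(\vec Q_j)+N\big(\Ch(\vec w)-\Ch(\vec Q_j)\big)^2\geq c\,d_j(\vec w)^2 .
\]
\end{lemma}
\begin{proof}
We drop the index $j$ from $\omega,v,\gamma,\Gamma$ and $\vec Q$. Write
\[
w_0(x)=e^{i\omega\gamma v\cdot x}\phi(\Gamma x),\qquad \pi=w_1+v\cdot\nabla w_0+i\omega\gamma^{-1}w_0 .
\]
The map $\vec w\mapsto(\phi,\pi)$ is an isomorphism of $\HH$ which sends $\vec Q$ to $(q_\omega,0)$. Completing the square, we obtain
\[
S_j(\vec w)=\frac\gamma2\norm{\pi}_{L^2}^2+\int\tfrac12|\nabla\phi|^2+\tfrac12(1-\omega^2)|\phi|^2-F(\phi)\,dx .
\]
Thus $\vec Q$ is a critical point of the $C^2$ functional $S_j$, which gives the first estimate.

In these variables, the Hessian $B$ at $\vec Q$ is the direct sum of $\gamma\,\mathrm{Id}$, $L_+$ and $L_-=-\Delta+1-\omega^2-g(q_\omega^2)$. Since $q_\omega>0$, the operator $L_-$ is nonnegative and its kernel is spanned by $q_\omega$. So $B$ is a compact perturbation of a coercive form, it has exactly one negative direction, and $\ker B$ is the tangent space of the orbit.

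Now vary $\omega$ in \eqref{Qj}, keeping $v$ fixed, and let $Z=\partial_\omega\vec Q$. This belongs to $\HH$ by the exponential decay of $q_\omega$. Differentiating $S_{j,\omega}'(\vec Q)=0$ gives $BZ=\Ch'(\vec Q)$. Since $\Ch(\vec Q)=\omega\norm{q_\omega}^2_{L^2}$, (H2) gives $\langle BZ,Z\rangle<0$. Therefore $B\geq0$ on $\ker\Ch'(\vec Q)$, which is the $B$-orthogonal complement of $Z$, and its null vectors there are the elements of $\ker B$. By weak compactness, $B+2N\,\Ch'(\vec Q)\otimes\Ch'(\vec Q)$ is coercive on $(\ker B)^\perp$ for $N$ large. The second estimate follows from Taylor's formula at a point of the orbit nearest to $\vec w$.
\end{proof}

\section{Properties of the escape symbol}\label{sec:symbol}
Let $S^0$ be the class of smooth functions $b(y,\xi)$ on $\R^3\times\R^3$ such that $|\partial_y^\beta\partial_\xi^{\beta'}b|\leq C_{\beta\beta'}\langle\xi\rangle^{-|\beta'|}$ for all $\beta,\beta'$. Along a free trajectory of momentum $\xi$, the point $y=x/t$ satisfies $t\dot y=v(\xi)-y$. It therefore moves along a segment towards $v(\xi)$. This section is the only place where (H3) is used.

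\begin{proposition}\label{symbol}
Let $\nu_1,\dots,\nu_m\in(-1,1)$ satisfy $\gamma_{jk}>1+|\nu_j-\nu_k|$ for $j\neq k$. For every sufficiently small $r>0$, there are a real symbol $b\in S^0$ and $\mu>0$ such that
\begin{enumerate}
\item[a)] $b\geq\mu$;
\item[b)] $b(y,\xi)=s_{j,\nu_j}(\xi)$ if $|y-v_j|\leq r$;
\item[c)] $(v(\xi)-y)\cdot\nabla_yb\leq0$, and this function vanishes for $|y|\geq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
The point $(w,\sigma)=(v(\xi),\langle\xi\rangle^{-1})$ lies in the compact set $\mathbb D=\{|w|^2+\sigma^2=1,\ \sigma\geq0\}$. We construct $b$ as a function of $(y,w,\sigma)$. Set $e_j=\gamma_j(1-v_j\cdot w)$ and $s_j=e_j-\nu_j\sigma$. On $\mathbb D$ we have $e_j>0$ and $e_j\geq\sigma$, hence $s_j>0$.

\textbf{Step 1. (Ordering along a ray.)} Let $j\neq k$, and suppose that $v_k$ belongs to the segment $[v_j,w]$. Then $w=v_k+\lambda d$ with $d=v_k-v_j$ and $\lambda\geq0$. A direct expansion gives
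\[
(1-v_j\cdot w)(1-|v_k|^2)-(1-v_j\cdot v_k)(1-v_k\cdot w)=\lambda\big((1-|v_k|^2)|d|^2+(v_k\cdot d)^2\big)\geq0 .
\]
Multiplying by $\gamma_j\gamma_k^2$, we obtain $e_j\geq\gamma_{jk}e_k$. Consequently,
\[
s_j-s_k\geq(\gamma_{jk}-1)e_k-|\nu_j-\nu_k|\sigma\geq(\gamma_{jk}-1-|\nu_j-\nu_k|)e_k>0 .
\]
By compactness, there is $\mu>0$ such that $s_j\geq3\mu$ on $\mathbb D$ for all $j$, and such that for all small $r$ and all $j\neq k$,
\begin{equation}\label{order}
|y-v_j|\leq r\ \text{ and }\ [y,w]\cap B(v_k,3r)\neq\emptyset\quad\Longrightarrow\quad s_j\geq s_k+2\mu .
\end{equation}
We also take $r$ so small that the balls $B(v_k,3r)$ lie in the unit ball.

\textbf{Step 2. (Cut-off functions which decrease along trajectories.)} Let $0\leq\beta_k\in C_c^\infty(B(v_k,3r))$ be equal to $1$ on $B(v_k,2r)$, and define the smooth function
\[
G_k(y,w)=\beta_k(w)+|y-w|^2\int_0^1\beta_k\big(w+\lambda(y-w)\big)\lambda\,d\lambda .
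\]
It vanishes unless $[y,w]$ meets $B(v_k,3r)$. If $y=w+\varrho e$ with $|e|=1$, the second term equals $\int_0^\varrho\beta_k(w+se)s\,ds$. This has three consequences. First,
\begin{equation}\label{dG}
(w-y)\cdot\nabla_yG_k=-|y-w|^2\beta_k(y)\leq0 .
\end{equation}
Second, for $|y|\geq3$ the upper limit $\varrho$ may be replaced by $2$. So all the derivatives of $G_k$ are bounded for $y\in\R^3$ and $|w|\leq1$. Third, $G_k\geq r^2/2$ when $|y-v_k|\leq r$. Indeed, either $|w-v_k|\leq2r$ and $\beta_k(w)=1$, or $\varrho\geq r$ and $\beta_k(w+se)=1$ for $\varrho-r\leq s\leq\varrho$.

Let $\Theta$ be smooth and nondecreasing, with $\Theta(0)=0$ and $\Theta=1$ on $[r^2/2,\infty)$. We set $\pi_k=\Theta(G_k)$.

\textbf{Step 3. (Conclusion.)} Let $\varpi$ be an even smooth probability density supported in $[-\mu,\mu]$, and consider the regularized maximum
\[
M(t_0,\dots,t_m)=\int\max_i(t_i+\zeta_i)\prod_i\varpi(\zeta_i)\,d\zeta .
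\]
It is smooth and nondecreasing in each variable, and $M\geq t_0$. Moreover, $M=t_j$ whenever $t_j\geq t_i+2\mu$ for all $i\neq j$. We define
\[
b=M(\mu,\pi_1s_1,\dots,\pi_ms_m)\in S^0 .
\]
Property a) is clear, and c) follows from \eqref{dG}. If $|y-v_j|\leq r$, then $\pi_js_j=s_j\geq3\mu$. For $k\neq j$, either $\pi_k=0$, or $\pi_ks_k\leq s_j-2\mu$ by \eqref{order}. Hence $b=s_j$, which is b).
\end{proof}

For $t\geq1$, let $\Op_t(b)$ be the Weyl quantization of $b(x/t,\xi)$. The change of variables $x=ty$ turns it into a semiclassical operator with parameter $1/t$. We use the following facts for $b,b'\in S^0$, with errors measured in the operator norm on $L^2$; see \cite[Chapters 4 and 9]{Zw}:
\begin{gather}
\Op_t(b)=O(1),\qquad \Op_t(b)\Op_t(b')=\Op_t(bb')+O(t^{-1}),\label{comp}\\
i[\Lambda,\Op_t(b)]=t^{-1}\Op_t\big(v(\xi)\cdot\nabla_yb\big)+O(t^{-2}),\label{comm}\\
b\geq0\quad\Longrightarrow\quad\Op_t(b)\geq-Ct^{-1}.\label{Gard}
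\end{gather}
The last one is the sharp G\aa rding inequality. For the symbol of Proposition \ref{symbol}, property c) shows that $y\cdot\nabla_yb\in S^0$, and $\partial_t\Op_t(b)=-t^{-1}\Op_t(y\cdot\nabla_yb)$. Therefore c), \eqref{comm} and \eqref{Gard} give
\begin{equation}\label{Heis}
\partial_t\Op_t(b)+i[\Lambda,\Op_t(b)]\leq Ct^{-2}.
\end{equation}

\section{Proof of the dispersive estimates away from the Q-balls}\label{sec:disp}
We now fix the parameters. Let $\eta>0$ be so small that every family $(\nu_j)$ with $\nu_j\in\{\omega_j-\eta,\omega_j+\eta\}$ satisfies the hypothesis of Proposition \ref{symbol}. The families $(-\nu_j)$ then satisfy it too. Let $\rho>0$ be so small that the proposition applies with $r=7\rho$ to all these families, and that the balls $B(v_j,8\rho)$ are disjoint and lie in the unit ball. We write
\[
V_r=\{y:\ |y-v_j|\geq r\text{ for all }j\},
\]
and $\mathbf 1_r$ for the indicator function of $\{x/t\in V_r\}$.

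By the exponential decay of the Q-balls, there is $c_1>0$ with the following property. If $|x_j-v_jt|\leq\frac32\rho t$ for all $j$, then the $\HH$ and $L^6$ norms of the $j$-th Q-ball outside $B(v_jt,2\rho t)$ are $O(e^{-c_1t})$. So is the $L^2$ norm of the difference between $f$ of the sum of the Q-balls and the sum of their images under $f$.

\begin{definition}\label{close}
Let $\eps\geq e^{-c_1T}$. A solution $u$ is $\eps$-close on $[T,T^*]$ if for every $t\in[T,T^*]$ there are $\mathbf x(t)$ and $\vartheta(t)$ such that
\[
\norm{\vec u(t)-\vec R[\mathbf x(t),\vartheta(t)]}_\HH\leq\eps,\qquad |x_j(t)-v_jt|\leq\rho t .
\]
\end{definition}

In this section and the next one, $u$ is $\eps$-close on $[T,T^*]$, with $\eps$ small and $T$ large. All the constants are independent of $\eps$, $T$ and $T^*$. We put $I_n=[2^nT,2^{n+1}T]\cap[T,T^*]$. On $\{x/t\in V_{2\rho}\}$, the $\HH$ norm of $\vec u(t)$ and the $L^6$ norm of $u(t)$ are $O(\eps)$.

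\begin{lemma}\label{block}
For every $n\geq0$, we have $\norm{\mathbf 1_{3\rho}u}_{Y(I_n)}\lesssim\eps$.
\end{lemma}
\begin{proof}
Let $t_0\leq t\leq(1+\rho/4)t_0$, $x/t\in V_{3\rho}$ and $|x'-x|\leq t-t_0$. Then
\[
|x'-v_jt_0|\geq3\rho t-2(t-t_0)\geq\tfrac52\rho t_0 .
\]
Multiply $\vec u(t_0)$ by a smooth function of $x/t_0$ which equals $1$ on $V_{5\rho/2}$ and vanishes outside $V_{2\rho}$. The result has norm $O(\eps)$. By (F1), the corresponding solution agrees with $u$ at the points $(t,x)$ above, and by (F2) its $Y$ norm is $O(\eps)$. A bounded number of such time intervals covers $I_n$.
\end{proof}

The next estimate involves the derivative $\DD u=\nabla u+y\,\partial_tu$. Convex weights of the form $t\psi(x/t)$ go back to \cite{Gr}. A related identity for the Klein--Gordon equation on the line is used in \cite{Yu}.

\begin{lemma}[Morawetz estimate]\label{Mor}
We have
\[
\int_T^{T^*}\int_{y\in V_{4\rho},\,|y|\leq1}|\DD u|^2\,dx\,\frac{dt}t\lesssim\eps .
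\]
\end{lemma}
\begin{proof}
\textbf{Step 1. (The weight.)} Let $\psi_0$ be smooth, radial and convex, equal to $|y|^2$ for $|y|\leq2$ and to an affine function of $|y|$ for $|y|$ large. Let $\varsigma$ be smooth, convex and nondecreasing, constant on $[0,9\rho^2]$, with $\varsigma(s)=s$ for $s\geq16\rho^2$. Define
\[
\psi(y)=\psi_0(y)+\sum_j\big(\varsigma(|y-v_j|^2)-|y-v_j|^2\big),\qquad \varphi(t,x)=t\psi(x/t).
\]
Then $\psi$ is convex, it is affine on each $B(v_j,3\rho)$, and $\psi''=2\,\mathrm{Id}$ on $V_{4\rho}\cap\{|y|\leq1\}$. The functions $\partial_t\varphi$ and $\nabla\varphi$ are bounded. The function $\phi=\Box\varphi$ is supported in $\{y\in V_{3\rho}\}$, and $|\phi|+t|\partial_t\phi|+t^2|\Box\phi|\lesssim t^{-1}$.

\textbf{Step 2. (The identity.)} Let
\[
\mathcal L=\tfrac12(|\partial_tu|^2-|\nabla u|^2-|u|^2)+F(u),\qquad e=|\partial_tu|^2-\mathcal L,\qquad p=-\Ree(\overline{\partial_tu}\,\nabla u).
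\]
The local conservation laws read
\[
\partial_te+\operatorname{div}p=0,\qquad \partial_tp_i+\sum_k\partial_k\big(\Ree(\overline{\partial_iu}\,\partial_ku)+\delta_{ik}\mathcal L\big)=0 .
\]
We have $\nabla^2\varphi=t^{-1}\psi''$, $\nabla\partial_t\varphi=-t^{-1}\psi''y$ and $\partial_t^2\varphi=t^{-1}y\cdot\psi''y$. Hence $\mathcal I(t)=\int(e\,\partial_t\varphi+p\cdot\nabla\varphi)\,dx$ satisfies
\begin{equation}\label{dI}
\mathcal I'(t)=\frac1t\int\overline{\DD u}\cdot\psi''(y)\,\DD u\,dx-\int\phi\,\mathcal L\,dx .
\end{equation}

\textbf{Step 3. (The error terms.)} By \eqref{KG},
\[
\mathcal L=\tfrac14\Box|u|^2+F(u)-\tfrac12\overline uf(u).
\]
After integration by parts in $t$ and $x$, the first term contributes $O(\eps^2/T)$ to the time integral of $\int\phi\mathcal L\,dx$. By \eqref{Holder} and Lemma \ref{block}, the other two contribute at most
\[
C\int_T^{T^*}t^{-1}\eps\norm{\mathbf 1_{3\rho}u}_*^3\,dt\lesssim\sum_n(2^nT)^{-1}\eps^4\lesssim\eps^4 .
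\]

Finally, $\mathcal I$ is a Lipschitz function of $\vec u$ on bounded subsets of $\HH$. If $\psi(y)=\psi_j^0+\psi_j^1\cdot y$ on $B(v_j,3\rho)$, then $\partial_t\varphi=\psi_j^0$ and $\nabla\varphi=\psi_j^1$ there. Therefore
\[
\mathcal I(t)=\sum_j\big(\psi_j^0E(\vec Q_j)+\psi_j^1\cdot P(\vec Q_j)\big)+O(\eps),
\]
and $\mathcal I(T^*)-\mathcal I(T)=O(\eps)$. The lemma follows by integrating \eqref{dI}.
\end{proof}

Let $\chi(y)$ be smooth with values in $[0,1]$, equal to $1$ on $V_{5\rho}$ and to $0$ outside $V_{4\rho}$. The exterior field
\[
z=\chi(x/t)\,u
\]
satisfies $\norm{\vec z(t)}_\HH\lesssim\eps$. It solves
\begin{equation}\label{eqz}
(\Box+1)z=h_0+\sum_{j=1}^mh_j,\qquad h_0=\mathbf 1_{5\rho}f(z),\qquad h_j=\mathbf 1_{\{|y-v_j|<5\rho\}}\big([\Box,\chi]u+\chi f(u)\big),
\end{equation}
where
\begin{equation}\label{commz}
[\Box,\chi]u=-\frac2t(\nabla\chi)(y)\cdot\DD u+(\Box\chi)u,\qquad |\Box\chi|\lesssim t^{-2}.
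\end{equation}

\begin{proposition}[Global exterior Strichartz estimate]\label{ext}
We have
\[
\norm{z}_{Y([T,T^*])}\lesssim\eps^{1/2},\qquad \sup_{n\geq0}\norm{h_j}_{L^1(I_n;L^2)}\lesssim\eps\quad(1\leq j\leq m).
\]
\end{proposition}
\begin{proof}
The second bound follows from \eqref{commz}, \eqref{Holder} and Lemma \ref{block}. For the first one, let $D_n^2$ be the part of the integral in Lemma \ref{Mor} which corresponds to $t\in I_n$. Thus $\sum_nD_n^2\lesssim\eps$.

Fix $\tau\in[T,T^*]$ and put $I_n'=I_n\cap[T,\tau]$. We have $|\chi f(u)|\lesssim\mathbf 1_{3\rho}(|u|^2+|u|^4)|z|$. So \eqref{commz}, the Cauchy--Schwarz inequality in time, \eqref{Holder} and Lemma \ref{block} give
\[
\norm{h_j}_{L^1(I_n';L^2)}\lesssim D_n+2^{-n}\eps+\eps^2\norm{z}_{Y(I_n')}\qquad(1\leq j\leq m).
\]
These sources are supported in $\{|x|\leq t\}$, and we apply Corollary \ref{cube} to them. To the data and to $h_0$ we apply \eqref{Str}, using $\norm{h_0}_{L^2}\lesssim\norm{z}_*^3$. With $\mathcal N(\tau)=\norm{z}_{Y([T,\tau])}$, we obtain
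\[
\mathcal N(\tau)\lesssim\eps^{1/2}+\eps^2\mathcal N(\tau)+\mathcal N(\tau)^3 .
\]
The function $\mathcal N$ is finite and continuous, and $\mathcal N(T)=0$. Hence $\mathcal N(T^*)\lesssim\eps^{1/2}$ when $\eps$ is small.
\end{proof}

\section{Proof of the monotonicity formula}\label{sec:mono}
Choose smooth functions $\theta_0(y),\dots,\theta_m(y)$ with values in $[0,1]$ and $\sum_{j=0}^m\theta_j^2=1$. For $j\geq1$, we require that $\theta_j=1$ on $B(v_j,6\rho)$ and $\supp\theta_j\subset B(v_j,7\rho)$. Set
\[
u_j=\theta_ju,\qquad z_j=\theta_jz,\qquad a_\pm=a_\pm[\vec z].
\]
Note that $\vec u_j=\theta_j\vec u+O_\HH(\eps/t)$, and that $\vec u_j(t)$ is within $O(\eps)$ of $e^{i\vartheta_j(t)}\vec Q_j(\cdot-x_j(t))$.

Fix a family $\nu_j\in\{\omega_j-\eta,\omega_j+\eta\}$. Let $b_\pm$ be the symbols which Proposition \ref{symbol} provides for the families $(\pm\nu_j)$ and $r=7\rho$. We define
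\[
\mathcal Q(t)=\sum_\pm\big\langle\Op_t(b_\pm)a_\pm,a_\pm\big\rangle,\qquad \mathcal E(t)=\mathcal Q(t)-\sum_{j=1}^mS^0_{j,\nu_j}(\vec z_j),
\]
and the Lyapunov functional
\begin{equation}\label{Fdef}
\mathcal F(t)=\mathcal E(t)+\sum_{j=1}^mS_{j,\nu_j}(\vec u_j).
\end{equation}

\begin{lemma}\label{Elow}
There is $c>0$ such that, on $[T,T^*]$,
\[
c\norm{\theta_0\vec u(t)}_\HH^2-C\eps^2/t\leq\mathcal E(t)\leq C\norm{\vec z(t)}_\HH^2 .
\]
\end{lemma}
\begin{proof}
The upper bound follows from \eqref{comp}. For the lower bound, $[\Lambda,\theta_j]$ and $\partial_t\theta_j$ are $O(1/t)$ on $L^2$. Hence $a_\pm[\vec z_j]=\theta_ja_\pm+O_{L^2}(\eps/t)$. By property b), $\theta_j^2s_{j,\pm\nu_j}=\theta_j^2b_\pm$. So \eqref{diag} and \eqref{comp} give
\[
\mathcal E(t)=\sum_\pm\big\langle\Op_t(\theta_0^2b_\pm)a_\pm,a_\pm\big\rangle+O(\eps^2/t).
\]
By property a), the symbols $\theta_0^2(b_\pm-\mu)$ are nonnegative for some $\mu>0$. From \eqref{Gard}, we obtain
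\[
\mathcal E(t)\geq\mu\sum_\pm\norm{\theta_0a_\pm}_{L^2}^2-C\eps^2/t\geq\frac\mu2\norm{\theta_0\vec z}_\HH^2-C\eps^2/t .
\]
It remains to note that $\vec z=\vec u$ on the support of $\theta_0$.
\end{proof}

\begin{proposition}[Almost monotonicity]\label{mono}
We have
\[
\mathcal F(T^*)\leq\mathcal F(T)+C\big(\eps^2/T+\eps^{5/2}\big).
\]
\end{proposition}
\begin{proof}
We write $K_j=K_{j,\nu_j}$.

\textbf{Step 1. (Derivative of $\mathcal Q$.)} By \eqref{half}, \eqref{eqz} and \eqref{Heis},
\[
\mathcal Q'(t)\leq C\eps^2t^{-2}+\sum_{j=0}^m\sum_\pm\big\langle\Op_t(b_\pm)\,ih_j^\pm,a_\pm\big\rangle .
\]
The term $j=0$ is $O(\eps\norm{z}_*^3)$. For $j\geq1$, we have $h_j=\theta_jh_j$ and $(b_\pm-s_{j,\pm\nu_j})\theta_j=0$. By \eqref{comp}, we may therefore replace $\Op_t(b_\pm)$ by $s_{j,\pm\nu_j}(D)$, with an error $O(\eps t^{-1}\norm{h_j}_{L^2})$. Differentiating \eqref{diag} at $\vec z$ in the direction $(0,h_j)$ gives
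\[
\sum_\pm\big\langle s_{j,\pm\nu_j}(D)\,ih_j^\pm,a_\pm\big\rangle=\langle h_j,K_jz\rangle .
\]
Consequently,
\begin{equation}\label{dQ}
\mathcal Q'(t)\leq\sum_{j=1}^m\langle h_j,K_jz\rangle+C\Big(\eps^2t^{-2}+\eps\norm{z}_*^3+\eps t^{-1}\sum_{j=1}^m\norm{h_j}_{L^2}\Big).
\end{equation}

\textbf{Step 2. (Derivative of the local terms.)} For $1\leq j\leq m$, we have
\begin{align*}
(\Box+1)u_j&=f(u_j)+[\Box,\theta_j]u+\big(\theta_jf(u)-f(\theta_ju)\big),\\
(\Box+1)z_j&=[\Box,\theta_j]z+\theta_jh_0+h_j .
\end{align*}
The last two terms of the first equation are supported in the annulus $6\rho\leq|y-v_j|\leq7\rho$. Near this annulus $u=z$, so $[\Box,\theta_j]u=[\Box,\theta_j]z$ and $K_ju_j=K_jz_j$ there. On the support of $h_j$ we have $K_jz_j=K_jz$.

We subtract \eqref{dS0} from \eqref{dS}. The commutator terms cancel exactly. The remaining nonlinear terms are bounded pointwise by $C(|z|^3+|z|^5)$, and $\norm{K_jz_j}_{L^2}\lesssim\eps$. Hence
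\begin{equation}\label{dloc}
\frac d{dt}\Big(S_{j,\nu_j}(\vec u_j)-S^0_{j,\nu_j}(\vec z_j)\Big)=-\langle h_j,K_jz\rangle+O\big(\eps\norm{z}_*^3\big).
\end{equation}

\textbf{Step 3. (Conclusion.)} When \eqref{dQ} and \eqref{dloc} are added, the terms $\langle h_j,K_jz\rangle$ cancel. By Proposition \ref{ext},
\[
\int_T^{T^*}\eps\norm{z}_*^3\,dt\lesssim\eps^{5/2},\qquad \int_T^{T^*}\eps t^{-1}\norm{h_j}_{L^2}\,dt\lesssim\sum_n\frac{\eps^2}{2^nT}\lesssim\frac{\eps^2}T .
\]
Integrating over $[T,T^*]$ finishes the proof.
\end{proof}

\section{Proof of orbital stability}\label{sec:proof}
We first treat configurations which are already outgoing. In \S\ref{sub:out}, we assume that
\begin{equation}\label{init}
\norm{\vec u(T)-\vec R[\mathbf x^0,\vartheta^0]}_\HH\leq\alpha,\qquad |x_j^0-v_jT|\leq\rho T,
\end{equation}
and we set $\alpha_1=\alpha+e^{-c_1T}$.

\subsection{Outgoing configurations}\label{sub:out}

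\begin{lemma}\label{improve}
There is $C_0\geq1$ with the following property. Assume \eqref{init} with $T$ large. Suppose that $u$ is $\eps$-close on $[T,T^*]$, where $\eps\geq\alpha_1$ is small. Then there are $\mathbf x'$ and $\vartheta'$ such that
\[
\norm{\vec u(T^*)-\vec R[\mathbf x',\vartheta']}_\HH\leq C_0\big(\alpha_1+\eps T^{-1/2}+\eps^{5/4}\big),\qquad |x_j'-x_j(T^*)|\leq C_0\eps .
\]
\end{lemma}
\begin{proof}
Let $\Delta_j=\Ch(\vec u_j(T^*))-\Ch(\vec u_j(T))$, so that $|\Delta_j|\lesssim\eps$. Choose $\nu_j=\omega_j-\eta$ if $\Delta_j\geq0$, and $\nu_j=\omega_j+\eta$ otherwise. By \eqref{Fdef},
\[
\mathcal F(T^*)-\mathcal F(T)=\mathcal E(T^*)-\mathcal E(T)+\sum_{j=1}^m\Big(S_j(\vec u_j(T^*))-S_j(\vec u_j(T))+\eta|\Delta_j|\Big).
\]
By \eqref{init}, we have $\norm{\vec z(T)}_\HH+d_j(\vec u_j(T))\lesssim\alpha_1$. Lemmas \ref{coer} and \ref{Elow} then give
\[
\mathcal E(T)\lesssim\alpha_1^2,\qquad S_j(\vec u_j(T))=S_j(\vec Q_j)+O(\alpha_1^2),\qquad \Ch(\vec u_j(T))=\Ch(\vec Q_j)+O(\alpha_1).
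\]
In particular, for $\eps$ small,
\[
N\big(\Ch(\vec u_j(T^*))-\Ch(\vec Q_j)\big)^2\leq2N\Delta_j^2+C\alpha_1^2\leq\eta|\Delta_j|+C\alpha_1^2 .
\]
We now apply Lemmas \ref{coer} and \ref{Elow} at time $T^*$, together with Proposition \ref{mono}. This yields
\begin{equation}\label{gain}
\norm{\theta_0\vec u(T^*)}_\HH^2+\sum_{j=1}^md_j(\vec u_j(T^*))^2\lesssim\alpha_1^2+\eps^2/T+\eps^{5/2}.
\end{equation}

Let $e^{i\vartheta_j'}\vec Q_j(\cdot-x_j')$ be a point of the orbit nearest to $\vec u_j(T^*)$. It is within $O(\eps)$ of $e^{i\vartheta_j(T^*)}\vec Q_j(\cdot-x_j(T^*))$, hence $|x_j'-x_j(T^*)|\lesssim\eps$. Put $\bar\theta=\sum_{j\geq1}\theta_j$. Since these cut-off functions have disjoint supports, $\bar\theta^2=1-\theta_0^2$, and so
\[
\vec u=\sum_{j=1}^m\vec u_j+\frac{\theta_0}{1+\bar\theta}\,\theta_0\vec u+O_\HH(\eps/t).
\]
The lemma follows from \eqref{gain}.
\end{proof}

\begin{proposition}\label{outgoing}
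There are $A_1,\alpha_*,T_0>0$ such that, if \eqref{init} holds with $T\geq T_0$ and $\alpha\leq\alpha_*$, then $u$ exists on $[T,\infty)$. Moreover, for every $t\geq T$ there are $\mathbf x(t)$ and $\vartheta(t)$ with
\[
\norm{\vec u(t)-\vec R[\mathbf x(t),\vartheta(t)]}_\HH\leq A_1\alpha_1,\qquad |x_j(t)-x_j^0-v_j(t-T)|\leq A_1\alpha_1(t-T).
\]
\end{proposition}
\begin{proof}
Suppose that at a time $t_0\geq T$, the solution is within a small distance $\delta$ of $\vec R[\mathbf x,\vartheta]$, where $|x_j-v_jt_0|\leq\rho t_0$. We apply (F3) to the sum of the exact Q-balls with these parameters at time $t_0$. It shows that $u$ exists on $[t_0,t_0+1]$ and stays within $C_1(\delta+\alpha_1)$ of this sum, for a constant $C_1\geq1$.

Let $\eps=4C_0C_1\alpha_1$ and $\delta=C_0(\alpha_1+\eps T^{-1/2}+\eps^{5/4})$. If $T_0$ is large and $\alpha_*$ is small, then
\[
C_1(\delta+\alpha_1)\leq\eps,\qquad C_0\eps\leq\rho .
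\]
We claim that for every $n\geq0$, the solution exists and is $\eps$-close on $[T,T+n]$, and that it is within $\delta$ of some $\vec R[\mathbf x,\vartheta]$ at time $T+n$, where
\[
|x_j-x_j^0-v_jn|\leq C_0\eps n .
\]
For $n=0$ this is \eqref{init}. Assume it for $n$. Then $|x_j-v_j(T+n)|\leq\rho(T+n)$. By the first paragraph, $u$ is $\eps$-close on $[T,T+n+1]$, and on the last unit interval the centers move with the velocities $v_j$. Lemma \ref{improve} with $T^*=T+n+1$ restores the distance $\delta$, and it displaces each center by at most $C_0\eps$. This proves the claim, and the proposition follows with $A_1=4C_0^2C_1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\textbf{Step 1. (One Q-ball.)} When $m=1$, we may translate in time and take $T$ arbitrarily large in Proposition \ref{outgoing}. Thus a solution which starts within a small distance $\alpha'>0$ of the orbit of $\vec Q_j$ stays within $C\alpha'$ of it. Its center deviates from the straight line by at most $C\alpha'$ times the elapsed time. This proves the theorem for $m=1$. From now on $m\geq2$.

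\textbf{Step 2. (Times of order $L$.)} The velocities are distinct by (H3). So \eqref{nocoll} gives
\[
\ell=\min_{j\neq k}\inf_{s\geq0}|X_j-X_k+s(v_j-v_k)|>0 .
\]
Set $r=\ell L/10$. Choose $s_0\geq1$ with $|X_j|\leq\rho s_0/2$ for all $j$, and let $T=s_0L$.

Suppose that at a time $t_0\in[0,T]$ the solution is within $\alpha'$ of $\vec R[\mathbf x,\vartheta]$, where $|x_j-LX_j-v_jt_0|\leq r$. Here $\alpha'$ is small and $\alpha'\geq e^{-cL}$, with $c>0$ a small constant. The points $x_j$ are at mutual distances at least $8r$. Let $\zeta\in C_c^\infty(B(0,4))$ be equal to $1$ on $B(0,3)$. Consider the solutions $u^{(1)},\dots,u^{(m)}$ and $u^{(0)}$ whose data at time $t_0$ are
\[
\zeta\Big(\frac{x-x_j}r\Big)\vec u(t_0)\quad(1\leq j\leq m),\qquad\Big(1-\sum_{j}\zeta\Big(\frac{4(x-x_j)}r\Big)\Big)\vec u(t_0).
\]
By Step 1, $u^{(j)}$ exists for $t\geq t_0$ and stays within $C\alpha'$ of a single Q-ball. For $t\leq t_0+r/4$, the center of this Q-ball is within $r/2$ of $x_j$. By (F2), $u^{(0)}$ is global and has size $O(\alpha')$.

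For $t_0\leq t\leq t_0+r/4$, use $u^{(j)}$ on $B(x_j,5r/2)$ and $u^{(0)}$ outside $\bigcup_jB(x_j,3r/2)$. By (F1), these functions agree where the regions overlap, and together they form the solution $u$. By the exponential decay of the Q-balls, $\vec u(t)$ is therefore within $C\alpha'$ of some $\vec R[\mathbf x(t),\vartheta(t)]$, and
\[
|x_j(t)-x_j-v_j(t-t_0)|\leq C\alpha'(t-t_0).
\]

The interval $[0,T]$ is covered by at most $40s_0/\ell+1$ such steps, a number which does not depend on $L$. Starting from $\alpha'=\alpha+e^{-cL}$, we obtain \eqref{concl} on $[0,T]$ with some constant $A$. Indeed, if $\alpha_0$ is small and $L_0$ is large, the accumulated deviation of the centers is at most
\[
A(\alpha+e^{-cL})s_0L\leq\min(r,\rho T/2),
\]
so each step can be applied.

\textbf{Step 3. (Conclusion.)} At time $T$ we have $|x_j(T)-v_jT|\leq L|X_j|+\rho T/2\leq\rho T$. Hence \eqref{init} holds with $A(\alpha+e^{-cL})$ in place of $\alpha$. We may assume that $c\leq c_1$. Proposition \ref{outgoing} then gives \eqref{concl} for all $t\geq T$, after increasing $A$. \qed

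\appendix
\section{Proof of Lemma \ref{decay}}\label{app}
Normalize $\norm{\vec w(s)}_\HH=1$. For $t\leq10s$, the estimate follows from the conservation of energy and the Sobolev inequality. Let $t\geq10s$. By finite speed of propagation, $w(t)$ is supported in $\{|x|\leq t\}$.

\textbf{Step 1. (The region $|x|\leq t/2$.)} Inside the light cone, the fundamental solution of $\Box+1$ is
\[
G(t,x)=-\frac1{4\pi}\frac{J_1(\tau)}\tau,\qquad\tau=\sqrt{t^2-|x|^2}.
\]
The asymptotics of the Bessel function give $|G|+|\partial_tG|\lesssim t^{-3/2}$ for $t\geq1$ and $|x|\leq2t/3$. If $|x|\leq t/2$ and $|x'|\leq s$, then $|x-x'|\leq\frac23(t-s)$. Therefore, for $|x|\leq t/2$,
\[
|w(t,x)|\lesssim t^{-3/2}\big(\norm{w(s)}_{L^1}+\norm{\partial_tw(s)}_{L^1}\big)\lesssim(s/t)^{3/2}.
\]
Interpolating with $\norm{w(t)}_{L^2}\lesssim1$, we get $\norm{w(t)}_{L^6(|x|\leq t/2)}\lesssim s/t$.

\textbf{Step 2. (The region $t/2\leq|x|\leq t$.)} Let $\Omega=x_i\partial_k-x_k\partial_i$. The function $\Omega w$ is a free wave, and its data at time $s$ have norm $O(s)$ in $L^2\times H^{-1}$. Hence $\norm{\Omega w(t)}_{L^2}\lesssim s$.

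Cover the shell by a bounded number of polar coordinate patches, with coordinates $(|x|,t\phi_1,t\phi_2)$, and let $\zeta(x/t)$ be a cut-off function supported in one of them. The Jacobian of these coordinates is comparable to $1$. The radial derivative of $\zeta w(t)$ is $O(1)$ in $L^2$, and its two angular derivatives are $O(s/t)$ in $L^2$. We use the inequality
\[
\norm{\phi}_{L^6(\R^3)}\lesssim\prod_{i=1}^3\norm{\partial_i\phi}_{L^2}^{1/3},
\]
which follows from the Sobolev inequality by scaling each variable separately. It gives $\norm{\zeta w(t)}_{L^6}\lesssim(s/t)^{2/3}$. Summing over the patches completes the proof. \qed

\end{document}
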